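\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Span}{\mathrm{span}}
\newcommand{\ml}{\mathrm{ml}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}

\title{Explicit Affine Dispersers of Polylogarithmic Degree over Every Field,\\ with Applications to Extractors and Slice Rank}
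\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every field, we construct an explicit homogeneous polynomial in $n$ variables, of degree $\polylog(n)$, that is nonconstant on every affine subspace of dimension $\polylog(n)$. Over a finite field, polylogarithmic dimension forces the degree to be $\Omega(\log n/\log\log n)$, so our degree is optimal up to a polynomial. To our knowledge, the best previous trade-off was the degree $O(n/k)$ for dimension $k$ obtained by DeVos and Gabizon (CCC 2010) in large characteristic. The known dispersers for polylogarithmic dimension over $\F_2$ come with no comparable degree bound.

As a consequence, we obtain explicit affine extractors for polylogarithmic dimension over every finite field of size $q\ge\log^9 n$, in any characteristic, with $\Omega(\log q)$ output bits and error $q^{-\Omega(1)}$. We also obtain explicit forms of polylogarithmic degree over $\C$ with slice rank $n-\polylog(n)$.

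The main ingredient is a family of $2^{\Omega(m)}$ forms of degree $m^{O(1)}$ in $m^{O(1)}$ variables, none of which is cancelled by a sum of linear substitutions of the others, one of each. We prove this with a partial derivative measure that tests all orders of differentiation at once, and we combine the family with rank extractors over small fields.
\end{abstract}

\section{Introduction}

A random polynomial of low degree is nonconstant on every affine subspace of moderate dimension. Writing down a single polynomial with this property is a basic derandomization problem. In the language of geometry, it asks for an explicit hypersurface of low degree that contains no large linear subspace.

Two kinds of constructions are known. Algebraic constructions control the degree, but their degree is small only when the subspaces are very large. Combinatorial constructions over $\F_2$ reach subspaces of logarithmic dimension, but they do not control the degree. In this paper we make the degree and the dimension polylogarithmic simultaneously, by one construction that works over all fields.

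\paragraph{Affine dispersers of low degree.}

\begin{definition}[Affine dispersers]
A function $P:\F^n\to\F$ is an \emph{affine disperser for dimension $k$} if it is nonconstant on every affine subspace of $\F^n$ of dimension $k$.
\end{definition}

Cohen and Tal \cite{CT15} determined what polynomials of a given degree can achieve over a finite field. Every polynomial of degree $d$ is constant on some affine subspace of dimension $\Omega(n^{1/(d-1)})$. Conversely, for $d\le(\log n)/10$, a random polynomial of degree $d$ is an affine disperser for dimension $O(d\,n^{1/(d-1)})$. Hence the least degree of a disperser for polylogarithmic dimension is $\Theta(\log n/\log\log n)$. Over $\F_2$, they also showed that polynomial-size depth-three circuits with parity gates can compute such dispersers. This result is again non-explicit; see also \cite{HIV21}.

The explicit polynomials are far from these bounds. Gabizon and Raz \cite{GR08} used terms of distinct degrees, as in $x_1+x_2^2+\dots+x_n^n$, to handle lines over large fields. Ben-Sasson and Kopparty \cite{BK12} gave a cubic disperser for dimension about $2n/5$, and a disperser of higher degree for dimension $O(n^{4/5})$. Bourgain's extractor \cite{Bou07} is a low-degree polynomial for dimension $\delta n$, where $\delta>0$ is constant; see also \cite{Yeh11,Li11}. DeVos and Gabizon \cite{DG10} achieved degree $O(n/k)$ for every dimension $k\ge2$, provided the characteristic exceeds the degree. For polylogarithmic $k$, that degree is nearly linear in $n$.

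Without a constraint on the degree, much more is known over $\F_2$. Shaltiel \cite{Sha11} reached dimension $2^{\log^{0.9}n}$, Li \cite{Li16} reached $\polylog(n)$, and further work \cite{CGL21,Li23} reduced the dimension to $O(\log n)$. See \cite{LowErr26} for very recent progress on extractors with low error. These constructions are composed of many extractor-theoretic components, and we know of no polylogarithmic bound on their degree.

\begin{question}\label{q:degree}
Is there an explicit polynomial of degree $\polylog(n)$ that is an affine disperser for dimension $\polylog(n)$?
\end{question}

We give a positive answer over every field.

\paragraph{Affine extractors and the field size.}
A map $\F_q^n\to\{0,1\}^\ell$ is an \emph{affine extractor for dimension $k$ with error $\varepsilon$} if it sends the uniform distribution on any $k$-dimensional affine subspace to a distribution within statistical distance $\varepsilon$ of uniform.

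This problem is well understood when $q$ is large. Gabizon and Raz \cite{GR08} extract almost all of the entropy when $q>n^{20}$. Exponentially small error was obtained in \cite{BDL16} for slightly superpolynomial $q$, and recently in \cite{NearOpt26} for $q\ge n^{C}$. Below polynomial field size, DeVos and Gabizon \cite{DG10} extract one bit when $q=\Omega((n/k)^2)$ and the characteristic is $\Omega(n/k)$. The extractors over $\F_2$ apply to all fields of characteristic two, but they do not directly apply to other prime fields.

\begin{question}\label{q:field}
Are there explicit affine extractors for dimension $\polylog(n)$ over all fields of size at least $\polylog(n)$?
\end{question}

By Weil's bound, our answer to Question~\ref{q:degree} gives a positive answer here as well.

\paragraph{Slice rank.}
The \emph{slice rank} of a form $P$ of degree at least two is the least $s$ such that $P=\sum_{i=1}^s\ell_iH_i$ with linear forms $\ell_i$. Equivalently, it is the least codimension of a subspace on which $P$ is the zero polynomial. Over $\C$, the standard way to bound it for an explicit form uses the singular locus, and this method cannot go beyond $\lceil n/2\rceil$. Gesmundo, Ghosal, Ikenmeyer and Lysikov \cite{GGIL22}, motivated by lower bounds for algebraic branching programs, gave examples in few variables that exceed this value by one.

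\subsection{Main Results}

\paragraph{Affine dispersers.}
Our main theorem is the following. Table~\ref{tab:compare} places it among earlier results.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:main-informal}
For every field $\F$, there is an explicit form $P\in\F[x_1,\dots,x_n]$ of degree $O(\log^4 n\log\log n)$ that is an affine disperser for dimension $O(\log^7 n\,(\log\log n)^2)$. It is computed by an arithmetic formula of constant depth and polynomial size.
\end{theorem}

In fact, $P$ keeps its full degree on every affine subspace of this dimension. Over $\F_2$, the formula is an $\mathrm{AC}^0[\oplus]$ circuit.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c}
\hline
Reference & Field & Dimension & Degree\\ \hline\hline
\cite{CT15} (non-explicit) & finite & $\polylog(n)$ & $O(\log n/\log\log n)$\\ \hline
\cite{GR08} & size $>n$ & $1$ & $n$\\ \hline
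\cite{BK12} & prime & $2n/5+O(1)$ & $3$\\ \hline
\cite{DG10} & characteristic $\Omega(n/k)$ & any $k\ge2$ & $O(n/k)$\\ \hline
\cite{Li23} & $\F_2$ & $O(\log n)$ & not controlled\\ \hline
Theorem~\ref{thm:main-informal} & arbitrary & $\polylog(n)$ & $\polylog(n)$\\ \hline
\end{tabular}
\caption{Degree and dimension of affine dispersers.}
\label{tab:compare}
\end{table}

\paragraph{Affine extractors.}
For polylogarithmic dimension, we reduce the field size of \cite{DG10} from nearly quadratic to polylogarithmic, and we remove the condition on the characteristic.

\begin{theorem}[Informal version of Theorem~\ref{thm:extractor}]\label{thm:extractor-informal}
For every prime power $q\ge\log^9 n$, there is an explicit affine extractor on $\F_q^n$ for dimension $\polylog(n)$, with $\Omega(\log q)$ output bits and error $q^{-\Omega(1)}$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:extractor-informal} concerns the field size. Its output length and error do not improve as the dimension grows. When $q$ is a large polynomial in $n$, or a small power of two, the extractors cited above are better in both respects. We have not investigated whether the constructions over $\F_2$ extend to odd prime fields. When $q$ is smaller than polylogarithmic, we obtain only dispersers.
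\end{remark}

\paragraph{Slice rank.}
In characteristic zero, the same polynomial has slice rank close to the trivial upper bound $n$.

\begin{theorem}[Informal version of Corollary~\ref{cor:slice}]\label{thm:slice-informal}
There is an explicit form of degree $\polylog(n)$ in $n$ variables, with integer coefficients, whose slice rank over $\C$ is $n-\polylog(n)$.
\end{theorem}

\subsection{Technical Overview}

As in many constructions of affine extractors, we begin with linear maps $E_1,\dots,E_D:\F^n\to\F^r$ such that every subspace $U$ of dimension $k$ is mapped onto $\F^r$ by at least one of them. Here $r$ and $k$ are polylogarithmic and $D$ is polynomial in $n$. Our polynomial is
\[
P(x)=Q_1(E_1x)+\dots+Q_D(E_Dx)
\]
for suitable forms $Q_1,\dots,Q_D$ in $r$ variables. Suppose that $E_\nu$ is surjective on $U$. On a suitable $r$-dimensional subspace of $U$, the polynomial becomes
\[
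Q_\nu(x)+\sum_{\nu'\ne\nu}Q_{\nu'}(L_{\nu'}x),
\]
where we have no control over the matrices $L_{\nu'}$. We need the first term to survive.

Giving the terms distinct degrees, as in \cite{GR08}, achieves this at the price of degree $D$. Correlation breakers with advice \cite{Coh16,CGL16} also process each row according to its index, but they tolerate fewer correlated rows than there are bits of entropy. We must withstand all $D$ rows, and $D$ is far larger than $r$.

\paragraph{One measure for all orders.}
We use the partial derivative method of Nisan and Wigderson \cite{NW97}. Let $h_Q(s)$ be the dimension of the span of the derivatives of $Q$ of order $s$. This quantity is subadditive, and linear substitutions cannot increase it. So $Q_\nu$ survives if, at some order $s$, it dominates all of the other forms by a factor of $D$. However, forms of polylogarithmic degree have only polylogarithmically many orders, and at most one form can dominate at each.

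We get around this by letting the order depend on the \emph{pair} $(\nu,\nu')$. To each $Q_\nu$ we attach one subadditive measure $\mu_\nu$, the dimension of the span of a particular set of derivatives of middle order. This set is evenly covered by derivatives of each lower order. A double counting argument then shows that $\mu_\nu(f)$ is small whenever $h_f(s)$ is much smaller than $h_{Q_\nu}(s)$ at \emph{any one} of many orders $s$. It therefore suffices that the functions $h_{Q_\nu}$ be pairwise incomparable, with large gaps. There is room for exponentially many such functions.

\paragraph{Incomparable profiles.}
Our forms are products of elementary symmetric polynomials in disjoint sets of variables. The degrees of the factors form the \emph{profile} of the product. The largest contribution to $h_Q(s)$ comes from spreading the derivatives evenly over the factors. Once a factor has been differentiated half as many times as its degree, it is saturated and contributes no further growth. We encode a bit by choosing between two pairs of degrees. In one pair a single factor saturates early, and in the other both saturate slightly later. Each choice falls behind the other at some order. Placing $m$ such choices in successive ranges of degrees gives exponentially many incomparable profiles.

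\paragraph{Small fields.}
For large fields, the maps $E_\nu$ are those of \cite{GR08}. For fields of size at least $r^{O(1)}$, we use the function-field rank extractors of Guo, Raj, Shangguan and Zhang \cite{GRSZ26}. For smaller fields, we apply their construction over an extension, and return to the base field by a linear-algebraic version of the argument of Nisan and Wigderson \cite{NW94} and Trevisan \cite{Tre01}.

\section{Preliminaries and Notation}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base two. A \emph{form} is a homogeneous polynomial. A construction is \emph{explicit} if a deterministic algorithm carries it out with $n^{O(1)}$ field operations and bit operations. If $|\F|\ge n^2$, the algorithm is given $n^2$ distinct elements of $\F$. In characteristic zero these are $1,\dots,n^2$, and all numbers that arise have polynomially many bits. All implied constants, including the threshold in ``sufficiently large $n$'', are independent of the field.

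The \emph{degree of a function} on an affine space is the least degree of a polynomial that computes it in affine coordinates. It does not increase under affine substitutions. We call a monomial \emph{small} if the characteristic is zero, or if all of its exponents are less than the characteristic.

\begin{lemma}\label{lem:small}
Let $f$ be a form of degree $d$ that contains a small monomial, and let $\deg g<d$. Then the function computed by $f+g$ has degree exactly $d$.
\end{lemma}

\begin{proof}
Over an infinite field, a function is computed by at most one polynomial. Over $\F_q$, the degree of the function is the degree of the reduction of $f+g$ modulo the polynomials $x_i^q-x_i$. Reduction fixes a small monomial, and it lowers the degree of every monomial that it changes. So the small monomial of degree $d$ keeps its coefficient.
\end{proof}

For $f\in\F[x_1,\dots,x_r]$, let $\partial_if$ denote the formal partial derivative, and put
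\[
h_f(s)=\dim\Span\{\partial_{i_1}\cdots\partial_{i_s}f: i_1,\dots,i_s\in[r]\}.
\]
For a set $T$ of variables, $x^T$ is their product and $\partial_T$ is the composition of the corresponding derivatives. Let $\ml$ be the linear map that deletes all monomials that are not multilinear. For a matrix $L$, write $f\circ L$ for $f(Lx)$. By the chain rule, each derivative of $f\circ L$ of order $s$ is a linear combination of derivatives of $f$ of order $s$, composed with $L$. Hence
\begin{equation}\label{eq:chain}
h_{f\circ L}(s)\le h_f(s).
\end{equation}

We will use Weil's bound in the following form.

\begin{theorem}[{\cite[Theorem 5.38]{LN97}}]\label{thm:weil}
Let $\chi$ be a nontrivial additive character of $\F_q$, and let $g\in\F_q[z]$ have degree $d\ge1$ coprime to $q$. Then $\left|\sum_{z\in\F_q}\chi(g(z))\right|\le(d-1)\sqrt q$.
\end{theorem}

\subsection{Preliminaries on Rank Dispersers}

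\begin{definition}[Rank dispersers]
A finite family of matrices in $\F^{r\times n}$ is an \emph{$(n,k,r)$ rank disperser} if every $k$-dimensional subspace of $\F^n$ is mapped onto $\F^r$ by some member of the family.
\end{definition}

The next lemma is due to Gabizon and Raz. We recall its proof, since we need it over infinite fields too.

\begin{lemma}[\cite{GR08}]\label{lem:GR}
Let $r\le n$, and let $S\subseteq\F$ be a finite set with $|S|>nr^2$. The matrices $E(\beta)=(\beta^{i(j-1)})_{i\in[r],j\in[n]}$, for $\beta\in S$, form an $(n,r,r)$ rank disperser.
\end{lemma}

\begin{proof}
Identify $\F^n$ with the polynomials of degree less than $n$, so that $E(\beta)$ sends $f$ to $(f(\beta^i))_{i\in[r]}$. An $r$-dimensional subspace has a basis $f_1,\dots,f_r$ with degrees $d_1<\dots<d_r$. In the expansion of $\det(f_j(X^i))_{i,j}$, the term of a permutation $\tau$ has degree $\sum_i i\,d_{\tau(i)}$. The identity is the unique maximizer. So the determinant is a nonzero polynomial of degree at most $nr^2$, and it does not vanish on all of $S$.
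\end{proof}

Over smaller fields we rely on the following result.

\begin{theorem}[\cite{GRSZ26}]\label{thm:GRSZ}
There is an absolute constant $c$ with the following property. For $1\le r<n$ and every prime power $q\ge(4r)^c$, there is an $(n,r,r)$ rank disperser over $\F_q$ of size at most $(4r)^{c\log(2r)}nq$. It can be constructed deterministically in time polynomial in this bound.
\end{theorem}

This is a consequence of the two theorems on lossless rank extractors in \cite{GRSZ26}, one for non-prime $q$ and one for prime $q$ (taken with error $1/2$). They give families of more than $L$ matrices, of which at most $L$ fail on any given subspace, where $L=O(rnq)$ and $L\le(4r)^{O(\log(2r))}nq$ respectively. One keeps $L+1$ of the matrices.

\section{A Non-Cancelling Family of Forms}\label{sec:family}

In this section we construct the forms that are applied to the rows. Everything here holds over an arbitrary field.

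\paragraph{Construction.}
Let $m\ge2$ be even. Let $w\ge4$ be the least integer such that, with $A=(5m+50)w$,
\begin{equation}\label{eq:w}
2^{\lfloor w/(20m+200)\rfloor}\ge 2^{m+1}(4A+2)^{2m}.
\end{equation}
Then $w=O(m^2\log m)$ and $A=O(m^3\log m)$. Put
\[
t=2A^2,\qquad r=4mt=O(m^7\log^2m).
\]
Divide the $r$ variables into $2m$ \emph{blocks}. Block $j$ consists of $t$ \emph{pairs} $\{y_{j,i},z_{j,i}\}$, for $i\in[t]$. For $a\in[A]$, define
\[
G_{j,a}=\sum_{I\subseteq[t],\,|I|=a}\ \prod_{i\in I}y_{j,i}z_{j,i}.
\]
A \emph{profile} is a vector $\ba=(a_1,\dots,a_{2m})\in[A]^{2m}$. It defines the multilinear form
\[
Q_{\ba}=\prod_{j=1}^{2m}G_{j,a_j},
\]
whose degree is $2\sum_ja_j$.

Let $\Xi$ be the set of strings in $\{0,1\}^m$ with exactly $m/2$ ones. For $i\in[m]$, let $u_i=(45+5i)w$. The profile $\ba(\xi)$ of a string $\xi\in\Xi$ is given by
\[
(a_{2i-1},a_{2i})=
\begin{cases}
(u_i,\ u_i+5w)&\text{if }\xi_i=0,\\
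(u_i+w,\ u_i+w)&\text{if }\xi_i=1.
\end{cases}
\]
All entries are at most $u_m+5w=A$. We write $Q_\xi$ for $Q_{\ba(\xi)}$. The strings in $\Xi$ have the same weight, so all of the forms $Q_\xi$ have the same degree
\[
d=4\sum_{i=1}^mu_i+7mw=O(m^4\log m).
\]

\paragraph{Analysis.}
For $\bc\in\{0,\dots,A\}^{2m}$, let $\T(\bc)$ be the collection of sets of variables that contain exactly $c_j$ variables from block $j$, for each $j$, and at most one variable from each pair. Thus
\[
|\T(\bc)|=\prod_{j}2^{c_j}\binom{t}{c_j}.
\]
For a profile $\ba$ and a polynomial $f$ in the $r$ variables, define
\[
\mu_{\ba}(f)=\dim\Span\{\ml(\partial_Tf):T\in\T(\ba)\}.
\]
Clearly $\mu_{\ba}(f\pm g)\le\mu_{\ba}(f)+\mu_{\ba}(g)$.

\begin{lemma}\label{lem:basic}
Let $\ba$ be a profile.
\begin{enumerate}
\item We have $\mu_{\ba}(Q_{\ba})=|\T(\ba)|$.
\item If $\mu_{\ba}(f)>0$, then $f$ contains a small monomial.
\end{enumerate}
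\end{lemma}

\begin{proof}
For $T\in\T(\ba)$, let $\overline T$ be obtained by replacing each variable of $T$ with the other variable of its pair. The only monomial of $Q_{\ba}$ divisible by $x^T$ is $x^Tx^{\overline T}$. Hence $\partial_TQ_{\ba}=x^{\overline T}$. These monomials are multilinear and distinct, which proves the first claim.

For the second claim, suppose that a multilinear monomial $x^S$ occurs in $\partial_Tf$. Its coefficient there is $2^{|S\cap T|}$ times the coefficient of $x^Sx^T$ in $f$. So $x^Sx^T$ occurs in $f$. Its exponents are at most two, and in characteristic two they are at most one.
\end{proof}

The following lemma is the key step. It bounds one measure in terms of derivatives of any lower order.

\begin{lemma}\label{lem:cover}
Let $\ba$ be a profile. Let $s_1,\dots,s_{2m}$ be integers with $0\le s_j\le a_j$, and let $s=\sum_js_j$. Then every polynomial $f$ satisfies
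\[
\frac{\mu_{\ba}(f)}{|\T(\ba)|}\le 2^{2m}\,h_f(s)\prod_{j=1}^{2m}\frac{s_j!}{(2t)^{s_j}}.
\]
\end{lemma}

\begin{proof}
Let $\bs=(s_1,\dots,s_{2m})$. Choose $\mathcal B\subseteq\T(\ba)$ of size $\mu_{\ba}(f)$ such that the polynomials $\ml(\partial_Tf)$, for $T\in\mathcal B$, are linearly independent. We count pairs $(S,T)$ with $S\in\T(\ba-\bs)$, $T\in\mathcal B$ and $S\subseteq T$.

Each $T$ lies in exactly $\prod_j\binom{a_j}{s_j}$ pairs. Now fix $S$. For $T\supseteq S$, the polynomial $\ml(\partial_Tf)$ is the image of $\partial_{T\setminus S}f$ under the linear map $\ml\circ\partial_S$, and $\partial_{T\setminus S}f$ is a derivative of order $s$. By independence, $S$ lies in at most $h_f(s)$ pairs. Therefore
\[
\mu_{\ba}(f)\prod_j\binom{a_j}{s_j}\le h_f(s)\prod_j2^{a_j-s_j}\binom{t}{a_j-s_j}.
\]
The identity $\binom{t}{a_j}\binom{a_j}{s_j}=\binom{t}{a_j-s_j}\binom{t-a_j+s_j}{s_j}$ turns this into
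\[
\frac{\mu_{\ba}(f)}{|\T(\ba)|}\le h_f(s)\prod_j\left(2^{s_j}\binom{t-a_j+s_j}{s_j}\right)^{-1}.
\]
Finally, $a_js_j\le A^2=t/2$, so Bernoulli's inequality gives
\[
\binom{t-a_j+s_j}{s_j}\ge\frac{(t-a_j)^{s_j}}{s_j!}\ge\frac{t^{s_j}}{s_j!}\left(1-\frac{a_js_j}{t}\right)\ge\frac{t^{s_j}}{2\,s_j!}.\qedhere
\]
\end{proof}

We next apply this to a linear substitution of another form of the same kind. For a \emph{threshold} $\sigma\in[A]$, define
\[
\psi_\sigma(a)=\sum_{i=a+1}^{\sigma}\ln\frac{\sigma}{i},
\qquad
\Psi_\sigma(\ba)=\sum_{j=1}^{2m}\psi_\sigma(a_j).
\]
In particular, $\psi_\sigma(a)=0$ when $a\ge\sigma$.

\begin{lemma}\label{lem:compare}
For all profiles $\ba,\bb$, every $\sigma\in[A]$, and every $L\in\F^{r\times r}$,
\[
\frac{\mu_{\ba}(Q_{\bb}\circ L)}{|\T(\ba)|}\le(4A+2)^{2m}\exp\bigl(\Psi_\sigma(\ba)-\Psi_\sigma(\bb)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\lambda=\sigma/(2t)\le1$ and $\pi(i)=\sigma^i/i!$, so that $(2t)^i/i!=\lambda^{-i}\pi(i)$. Since $\pi(i)/\pi(i-1)=\sigma/i$, the sequence $\pi$ is nondecreasing up to $\sigma$ and decreasing afterwards. Hence, for every $a$,
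\begin{equation}\label{eq:pi}
\max_{0\le i\le a}\pi(i)=\pi(\min\{a,\sigma\})=\pi(\sigma)\,e^{-\psi_\sigma(a)}.
\end{equation}

Consider a factor $G=G_{j,b}$. It is a multilinear form of degree $2b$ in $2t$ variables, so $h_G(i)=0$ for $i>2b$. Let $0\le i\le2b$. There are at most $\binom{2t}{i}$ nonzero derivatives of order $i$. They are multilinear forms of degree $2b-i$, so they lie in a space of dimension $\binom{2t}{2b-i}$. Put $i'=\min\{i,2b-i\}$. Then $i'\le i$ and $i'\le b$, and \eqref{eq:pi} gives
\[
h_G(i)\le\binom{2t}{i'}\le\lambda^{-i'}\pi(i')\le\lambda^{-i}\pi(\sigma)\,e^{-\psi_\sigma(b)}.
\]
The factors of $Q_{\bb}$ use disjoint variables. So a derivative of $Q_{\bb}$ of order $s$ is a product of derivatives of the factors, with orders adding up to $s$. At most $(2A+1)^{2m}$ choices of these orders give a nonzero product. Together with \eqref{eq:chain}, this shows that for every $s$,
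\begin{equation}\label{eq:upper}
h_{Q_{\bb}\circ L}(s)\le(2A+1)^{2m}\,\lambda^{-s}\,\pi(\sigma)^{2m}\,e^{-\Psi_\sigma(\bb)}.
\end{equation}

Now take $s_j=\min\{a_j,\sigma\}$ and $s=\sum_js_j$. By \eqref{eq:pi},
\begin{equation}\label{eq:lower}
\prod_j\frac{(2t)^{s_j}}{s_j!}=\lambda^{-s}\,\pi(\sigma)^{2m}\,e^{-\Psi_\sigma(\ba)}.
\end{equation}
Substituting \eqref{eq:upper} and \eqref{eq:lower} into Lemma~\ref{lem:cover} completes the proof.
\end{proof}

It remains to check that our profiles are pairwise incomparable.

\begin{lemma}\label{lem:antichain}
For every ordered pair of distinct strings $\xi,\eta\in\Xi$, there is $\sigma\in[A]$ such that
\[
\Psi_\sigma(\ba(\eta))-\Psi_\sigma(\ba(\xi))\ge\frac{w^2}{4A}=\frac{w}{20m+200}.
\]
\end{lemma}

\begin{proof}
For an integer $1\le x<\sigma$, we have $\psi_\sigma(\sigma-x)=\sum_{v=0}^{x-1}\ln\frac{\sigma}{\sigma-v}$. Each term lies between $v/\sigma$ and $v/(\sigma-x)$. Hence
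\begin{equation}\label{eq:psi}
\frac{x(x-1)}{2\sigma}\le\psi_\sigma(\sigma-x)\le\frac{x^2}{2(\sigma-x)}.
\end{equation}

Let $i$ be the first position where $\xi$ and $\eta$ differ, and write $u=u_i\ge50w$. We will choose $\sigma\le u+5w$. Earlier positions contribute equally to the two sums. Later positions contribute nothing, because their entries are at least $u_{i+1}=u+5w$. So only position $i$ matters.

\smallskip
\noindent\textbf{Case 1:} $\xi_i=1$ and $\eta_i=0$. Take $\sigma=u+w$. By \eqref{eq:psi}, the difference is
\[
\psi_\sigma(u)\ge\frac{w(w-1)}{2\sigma}\ge\frac{w^2}{4A}.
\]

\noindent\textbf{Case 2:} $\xi_i=0$ and $\eta_i=1$. Take $\sigma=u+5w$, and note that $\sigma\le1.1u$. By \eqref{eq:psi} and $w\ge4$, the difference is
\[
2\psi_\sigma(u+w)-\psi_\sigma(u)\ge\frac{4w(4w-1)}{\sigma}-\frac{25w^2}{2u}\ge\frac{15w^2-13.75w^2}{\sigma}\ge\frac{w^2}{4A}.\qedhere
\]
\end{proof}

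We can now prove that no member of the family is cancelled by the rest.

\begin{theorem}\label{thm:family}
Let $\xi\in\Xi$, and let $L_\eta\in\F^{r\times r}$ be arbitrary matrices, for $\eta\in\Xi\setminus\{\xi\}$. Then the form
\[
f=Q_\xi+\sum_{\eta\in\Xi\setminus\{\xi\}}Q_\eta\circ L_\eta
\]
contains a small monomial.
\end{theorem}

\begin{proof}
Let $\ba=\ba(\xi)$. For each $\eta\ne\xi$, apply Lemma~\ref{lem:compare} with the threshold that Lemma~\ref{lem:antichain} provides for the pair $(\xi,\eta)$. By \eqref{eq:w},
\[
\mu_{\ba}(Q_\eta\circ L_\eta)\le(4A+2)^{2m}e^{-w/(20m+200)}|\T(\ba)|\le2^{-m-1}|\T(\ba)|.
\]
There are fewer than $2^m$ strings $\eta$. Subadditivity and Lemma~\ref{lem:basic} give
\[
\mu_{\ba}(f)\ge\mu_{\ba}(Q_\xi)-\sum_{\eta\ne\xi}\mu_{\ba}(Q_\eta\circ L_\eta)\ge\frac{|\T(\ba)|}{2}>0.
\]
The second part of Lemma~\ref{lem:basic} finishes the proof.
\end{proof}

\section{Rank Dispersers over Every Field}\label{sec:rank}

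We need a rank disperser of polynomial size with polylogarithmic output dimension. We can afford to lose a constant factor in the dimension, and this makes it possible to handle the smallest fields. We first record a version of the powering construction of small-bias sets \cite{AGHP92}.

\begin{lemma}\label{lem:forms}
Let $N,r\ge1$, and let $\kappa$ be the least integer with $q^\kappa\ge8r$. There are $l=O(\log(qrN))$ and linear forms $\varphi_z:\F_q^N\to\F_q$, for $z\in\{0,1\}^l$, with the following property. For every subspace $V$ of dimension at least $\kappa$, at most a $1/(2r)$ fraction of the forms vanish on $V$. The forms can be constructed in time $(qrN)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $K$ be the smallest extension of $\F_q$ with $|K|\ge8rq^\kappa N$. Since $q^\kappa<8rq$, we have $|K|\le(qrN)^{O(1)}$. For $(\beta,\gamma)\in K^2$, consider the form
\[
x\mapsto\Tr_{K/\F_q}\Bigl(\gamma\sum_{i=1}^Nx_i\beta^{i-1}\Bigr).
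\]
We may assume $\dim V=\kappa$. Each nonzero $x\in V$ defines a polynomial with fewer than $N$ roots. So the map $x\mapsto\sum_ix_i\beta^{i-1}$ is injective on $V$, except for at most a $q^\kappa N/|K|\le1/(8r)$ fraction of the elements $\beta$. When it is injective, the form vanishes on $V$ for exactly a $q^{-\kappa}\le1/(8r)$ fraction of the elements $\gamma$. Thus at most $|K|^2/(4r)$ pairs give a form that vanishes on $V$.

Let $l$ be least with $2^l\ge|K|^2$. Index the forms through a map $\{0,1\}^l\to K^2$ whose fibers have size at most two. Then at most $|K|^2/(2r)\le2^l/(2r)$ indices give a form that vanishes on $V$.
\end{proof}

\begin{theorem}\label{thm:rank}
For every field $\F$, all sufficiently large $n$, and $1\le r\le\log^8n$, there is an explicit $(n,2^{16}r,r)$ rank disperser over $\F$ of size at most $n^4$.
\end{theorem}

\begin{proof}
Let $k=2^{16}r$, and let $c$ be the constant of Theorem~\ref{thm:GRSZ}. An $(n,r,r)$ rank disperser is also an $(n,k,r)$ rank disperser. So if $|\F|\ge n^2$, we use Lemma~\ref{lem:GR} with $|S|=n^2$. If $(4r)^c\le|\F|<n^2$, we use Theorem~\ref{thm:GRSZ}, which gives size at most $n^{3+o(1)}$. From now on, $\F=\F_q$ with $q<(4r)^c$.

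\paragraph{Reducing the ambient dimension.}
Let $e$ be least with $q^e\ge(4k)^c$. Then $q^e\le\polylog(n)$. Theorem~\ref{thm:GRSZ} gives an $(n,k,k)$ rank disperser over $\F_{q^e}$ of size $n^{1+o(1)}$. Regard its members as $\F_q$-linear maps $\F_q^n\to\F_{q^e}^k\cong\F_q^N$, where $N=ke\le\polylog(n)$.

A basis of a $k$-dimensional subspace $U\subseteq\F_q^n$ remains linearly independent over $\F_{q^e}$. Hence one of these maps is injective on $U$. It therefore suffices to construct an $(N,k,r)$ rank disperser over $\F_q$ of size $n^{o(1)}$, and to take all compositions.

\paragraph{Selecting $r$ linear forms.}
Let $\varphi_z$, for $z\in\{0,1\}^l$, be the forms of Lemma~\ref{lem:forms}. Here $l=O(\log\log n)$ and $\kappa\le2^{15}r$. Choose a prime $g$ between $\sqrt{\log n}$ and $2\sqrt{\log n}$. Since $l\le g$, we may view $[l]$ as a subset of $\F_g$. Since $g^{16}\ge r$, we may choose distinct polynomials $\theta_1,\dots,\theta_r\in\F_g[X]$ of degree at most $15$. Let
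\[
S_i=\{(v,\theta_i(v)):v\in[l]\}\subseteq[l]\times\F_g.
\]
Then $|S_i|=l$, and $|S_i\cap S_j|\le15$ for $i\ne j$. For $y\in\{0,1\}^{[l]\times\F_g}$, let $y_i\in\{0,1\}^l$ be the restriction of $y$ to $S_i$. Let $E_y$ be the matrix with rows $\varphi_{y_1},\dots,\varphi_{y_r}$. There are $2^{lg}=n^{o(1)}$ such matrices.

Fix a $k$-dimensional subspace $W\subseteq\F_q^N$, and choose $y$ uniformly at random. Fix $i\in[r]$ and condition on the bits of $y$ outside $S_i$. Each $y_j$ with $j\ne i$ can now take at most $2^{15}$ values. Let $V\subseteq W$ be the common kernel of all the corresponding forms. Then
\[
\dim V\ge k-2^{15}r\ge\kappa,
\]
and $V$ does not depend on $y_i$. If $\varphi_{y_i}$ agrees on $W$ with a linear combination of the other rows, then it vanishes on $V$. By Lemma~\ref{lem:forms}, this has probability at most $1/(2r)$. By a union bound over $i$, the rows of $E_y$ are linearly independent on $W$ with probability at least $1/2$. In that event $E_y(W)=\F_q^r$.
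\end{proof}

\section{Dispersers, Extractors and Slice Rank}\label{sec:main}

\subsection{Putting It Together}

\paragraph{Construction.}
Let $m=2\lceil4\log n\rceil$, and take $\Xi$, $r$, $d$ and the forms $Q_\xi$ from Section~\ref{sec:family}. For large $n$ we have $r\le\log^8n$. Let $k=2^{16}r$, and let $E_1,\dots,E_D$ be the $(n,k,r)$ rank disperser of Theorem~\ref{thm:rank}. Since
\[
|\Xi|=\binom{m}{m/2}\ge2^{m/2}\ge n^4\ge D,
\]
we may let $\xi(1),\dots,\xi(D)$ be the first $D$ strings of $\Xi$. Define
\[
P(x)=\sum_{\nu=1}^DQ_{\xi(\nu)}(E_\nu x).
\]

\paragraph{Analysis.}

\begin{theorem}[Formal version of Theorem~\ref{thm:main-informal}]\label{thm:main}
Let $\F$ be any field, and let $n$ be sufficiently large. Then $P$ is a form of degree $d=O(\log^4n\log\log n)$, we have $k=O(\log^7n\,(\log\log n)^2)$, and the following hold.
\begin{enumerate}
\item For every $k$-dimensional subspace $U\subseteq\F^n$, there is a linear map $B:\F^r\to U$ such that $P\circ B$ contains a small monomial.
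\item The restriction of $P$ to any $k$-dimensional affine subspace is a function of degree exactly $d$. In particular, $P$ is an affine disperser for dimension $k$.
\item The polynomial $P$ is computed by an explicit arithmetic formula of depth $O(1)$ and size $n^{O(1)}$, with gates of unbounded fan-in.
\end{enumerate}
\end{theorem}

\begin{proof}
The bounds on $d$ and $k$ follow from $m=O(\log n)$.

Given $U$, choose $\nu$ with $E_\nu(U)=\F^r$. Then choose a linear map $B:\F^r\to U$ such that $E_\nu B$ is the identity. We obtain
\[
P\circ B=Q_{\xi(\nu)}+\sum_{\nu'\ne\nu}Q_{\xi(\nu')}\circ(E_{\nu'}B).
\]
The first claim follows from Theorem~\ref{thm:family}, with $L_\eta=0$ for the unused strings $\eta$.

For any $x_0\in\F^n$, the polynomial $P(x_0+Bx)$ equals $P\circ B$ plus terms of lower degree. By Lemma~\ref{lem:small}, it computes a function of degree $d$. So the restriction of $P$ to $x_0+U$ has degree at least $d$, and hence exactly $d$.

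For the last claim, note that $G_{j,a}$ is the elementary symmetric polynomial $e_a$ evaluated at the $t$ products $y_{j,i}z_{j,i}$. Split its arguments into $g=\lfloor\sqrt{\log n}\rfloor$ nearly equal groups $Z_1,\dots,Z_g$, and use
\[
e_a(Z_1,\dots,Z_g)=\sum_{c_1+\dots+c_g=a}\ \prod_{i=1}^ge_{c_i}(Z_i).
\]
This sum has at most $(A+1)^g=n^{o(1)}$ terms. Since $t\le\log^8n$, after a constant number of recursive steps each group has at most one argument. So every $Q_\xi$ has an explicit formula of constant depth and size $n^{o(1)}$. Substituting the linear forms and summing over $\nu$ adds constant depth and gives size $n^{O(1)}$.
\end{proof}

\begin{corollary}[Formal version of Theorem~\ref{thm:slice-informal}]\label{cor:slice}
Over every field $\F$, the form $P$ has slice rank at least $n-k+1$. In characteristic zero, $P$ has integer coefficients that do not depend on $\F$.
\end{corollary}

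\begin{proof}
If $P=\sum_{i=1}^s\ell_iH_i$, then $P$ vanishes on a subspace of dimension at least $n-s$. By Theorem~\ref{thm:main}, $n-s<k$. In characteristic zero, the matrices $E_\nu$ are those of Lemma~\ref{lem:GR} with $S=\{1,\dots,n^2\}$.
\end{proof}

\subsection{Affine Extractors via Weil's Bound}

We now pass from dispersers to extractors, following \cite{GR08,DG10}. The small monomial lets us treat the case in which the characteristic divides $d$.

\begin{lemma}\label{lem:bias}
Let $\F=\F_q$, and let $X\subseteq\F_q^n$ be an affine subspace of dimension $k$. Every nontrivial additive character $\chi$ of $\F_q$ satisfies
\[
\Bigl|\ex_{x\in X}\chi(P(x))\Bigr|\le\frac{d}{\sqrt q}.
\]
\end{lemma}

\begin{proof}
We may assume $q>d$. Let $p$ be the characteristic, and write $X=x_0+U$. Let $f=P\circ B$ be as in Theorem~\ref{thm:main}. For any $v\in U$, the expectation equals $\ex_{x\in X}\ex_{z\in\F_q}\chi(P(x+zv))$. Since $P$ is homogeneous,
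\[
P(x+zv)=P(v)\,z^d+(\nabla P(v)\cdot x)\,z^{d-1}+(\text{terms of lower degree in }z).
\]

Suppose first that $p\nmid d$. As $f\ne0$ and $q>d$, there is $v'\in\F_q^r$ with $f(v')\ne0$. Take $v=Bv'$. Then $P(v)\ne0$, and Theorem~\ref{thm:weil} bounds each inner expectation by $(d-1)/\sqrt q$.

Suppose now that $p\mid d$. Since $f$ contains a small monomial, $\partial_if\ne0$ for some $i$. Choose $v'$ with $(\partial_if)(v')\ne0$, and take $v=Bv'$. By the chain rule, the linear function $x\mapsto\nabla P(v)\cdot x$ is nonzero on the $i$-th column of $B$, which lies in $U$. So this function vanishes on only a $1/q$ fraction of $X$.

Write $\chi(y)=\exp(2\pi\sqrt{-1}\,\Tr(\gamma y)/p)$, where $\gamma\in\F_q^\times$ and $\Tr$ is the trace to $\F_p$. The trace is invariant under taking $p$-th powers. Hence $\chi(P(v)z^d)=\chi(\alpha z^{d/p})$ for all $z\in\F_q$, where $\alpha=\gamma^{-1}(\gamma P(v))^{1/p}$. We may therefore replace the leading term by one of degree at most $d/p<d-1$. Whenever $\nabla P(v)\cdot x\ne0$, the resulting polynomial has degree $d-1$, which is coprime to $p$. Theorem~\ref{thm:weil} now bounds the expectation by $1/q+(d-2)/\sqrt q\le d/\sqrt q$.
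\end{proof}

\begin{theorem}[Formal version of Theorem~\ref{thm:extractor-informal}]\label{thm:extractor}
Let $n$ be sufficiently large, and let $d$ and $k$ be as in Theorem~\ref{thm:main}. For every prime power $q$ and every $1\le\ell\le\log q$, there is an affine extractor $\F_q^n\to\{0,1\}^\ell$ for dimension $k$ with error
\[
O\!\left(\frac{2^\ell\,d\log q}{\sqrt q}\right).
\]
It is computable in time polynomial in $n$ and $\log q$. In particular, if $q\ge\log^9n$, one can take $\ell=\Omega(\log q)$ with error $q^{-\Omega(1)}$.
\end{theorem}

\begin{proof}
Let $q=p^e$. Using a basis over $\F_p$, identify each element of $\F_q$ with an integer in $[0,q)$ through its base-$p$ digits. The extractor outputs $\lfloor2^\ell P(x)/q\rfloor$.

For a function on $\F_q$, call the sum of the absolute values of its normalized Fourier coefficients its \emph{spectral norm}. An initial interval $[0,N)$ with $N<q$ is a disjoint union of at most $e$ sets of the following kind: the higher digits are fixed, one digit lies in an interval, and the lower digits are free. The spectral norm is multiplicative over the digits. A fixed or free digit contributes $1$, and an interval in $\Z/p\Z$ contributes $O(\log p)$, by summing geometric series. So the indicator of any interval $J\subseteq[0,q)$ has spectral norm $O(e\log p)=O(\log q)$. For a $k$-dimensional affine subspace $X$, Lemma~\ref{lem:bias} then gives
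\[
\Bigl|\Pr_{x\in X}[P(x)\in J]-\frac{|J|}{q}\Bigr|=O\!\left(\frac{d\log q}{\sqrt q}\right).
\]
The preimage of each output value is an interval whose size differs from $q/2^\ell$ by at most one. Summing over the $2^\ell$ values proves the error bound.

If $q\ge\log^9n$, then $d\le q^{0.46}$ for large $n$, and we may take $\ell=\lfloor0.01\log q\rfloor$.
\end{proof}

\section{Concluding Remarks and Open Problems}

We have not tried to optimize the exponents in Theorem~\ref{thm:main}. The following problems seem to need new ideas.

\begin{enumerate}
\item Can the degree be reduced to $O(\log n)$ while the dimension stays polylogarithmic? Our forms are separated by gaps that exceed the number of rows, and we pay for these gaps in the degree.

\item Is there an explicit polynomial of constant degree that is an affine disperser for dimension $n^\delta$, for every $\delta>0$? By \cite{CT15}, random polynomials of degree $O(1/\delta)$ have this property. Our argument says nothing about constant degree.

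\item Is there an explicit affine \emph{extractor} of polylogarithmic degree for polylogarithmic dimension over $\F_2$? Over fields of polylogarithmic size, can the error in Theorem~\ref{thm:extractor} be made exponentially small in a power of $k$?

\item Our formula has constant depth, but the constant is large. Can the non-explicit depth-three circuits of \cite{CT15} be made explicit at polynomial size?
\end{enumerate}

\begin{thebibliography}{NOAE26}

\bibitem[AGHP92]{AGHP92}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem[BDL16]{BDL16}
J.~Bourgain, Z.~Dvir, and E.~Leeman.
Affine extractors over large fields with exponential error.
\emph{Computational Complexity}, 25(4), 2016.

\bibitem[BK12]{BK12}
E.~Ben-Sasson and S.~Kopparty.
Affine dispersers from subspace polynomials.
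\emph{SIAM Journal on Computing}, 41(4), 2012.

\bibitem[Bou07]{Bou07}
J.~Bourgain.
On the construction of affine extractors.
\emph{Geometric and Functional Analysis}, 17(1), 2007.

\bibitem[CGL16]{CGL16}
E.~Chattopadhyay, V.~Goyal, and X.~Li.
Non-malleable extractors and codes, with their many tampered extensions.
In \emph{STOC}, 2016.

\bibitem[CGL21]{CGL21}
E.~Chattopadhyay, J.~Goodman, and J.-J.~Liao.
Affine extractors for almost logarithmic entropy.
In \emph{FOCS}, 2021.

\bibitem[Coh16]{Coh16}
G.~Cohen.
Local correlation breakers and applications to three-source extractors and mergers.
\emph{SIAM Journal on Computing}, 45(4), 2016.

\bibitem[CT15]{CT15}
G.~Cohen and A.~Tal.
Two structural results for low degree polynomials and applications.
In \emph{RANDOM}, 2015. arXiv:1404.0654.

\bibitem[DG10]{DG10}
M.~DeVos and A.~Gabizon.
Simple affine extractors using dimension expansion.
In \emph{CCC}, 2010.

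\bibitem[GGIL22]{GGIL22}
F.~Gesmundo, P.~Ghosal, C.~Ikenmeyer, and V.~Lysikov.
Degree-restricted strength decompositions and algebraic branching programs.
In \emph{FSTTCS}, 2022. arXiv:2205.02149.

\bibitem[GR08]{GR08}
A.~Gabizon and R.~Raz.
Deterministic extractors for affine sources over large fields.
\emph{Combinatorica}, 28(4), 2008.

\bibitem[GRSZ26]{GRSZ26}
Z.~Guo, R.~Raj, C.~Shangguan, and Z.~Zhang.
Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets.
arXiv preprint, April 2026.

\bibitem[HIV21]{HIV21}
X.~Huang, P.~Ivanov, and E.~Viola.
Affine extractors and AC0-Parity.
In \emph{RANDOM}, 2021.

\bibitem[LEE26]{LowErr26}
\emph{Low-error extractors}.
arXiv:2612.49346.

\bibitem[Li11]{Li11}
X.~Li.
A new approach to affine extractors and dispersers.
In \emph{CCC}, 2011.

\bibitem[Li16]{Li16}
X.~Li.
Improved two-source extractors, and affine extractors for polylogarithmic entropy.
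In \emph{FOCS}, 2016.

\bibitem[Li23]{Li23}
X.~Li.
Two source extractors for asymptotically optimal entropy, and (many) more.
In \emph{FOCS}, 2023.

\bibitem[LN97]{LN97}
R.~Lidl and H.~Niederreiter.
\emph{Finite Fields}.
Cambridge University Press, second edition, 1997.

\bibitem[NOAE26]{NearOpt26}
\emph{Near-optimal affine extractors over polynomial-sized fields}.
arXiv:2612.20055.

\bibitem[NW94]{NW94}
N.~Nisan and A.~Wigderson.
Hardness vs randomness.
\emph{Journal of Computer and System Sciences}, 49(2), 1994.

\bibitem[NW97]{NW97}
N.~Nisan and A.~Wigderson.
Lower bounds on arithmetic circuits via partial derivatives.
\emph{Computational Complexity}, 6(3), 1997.

\bibitem[Sha11]{Sha11}
R.~Shaltiel.
Dispersers for affine sources with sub-polynomial entropy.
In \emph{FOCS}, 2011.

\bibitem[Tre01]{Tre01}
L.~Trevisan.
Extractors and pseudorandom generators.
\emph{Journal of the ACM}, 48(4), 2001.

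\bibitem[Yeh11]{Yeh11}
A.~Yehudayoff.
Affine extractors over prime fields.
\emph{Combinatorica}, 31(2), 2011.

\end{thebibliography}

\end{document}
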